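# A first-order criterion for EVI gradient flows, with applications to RCD, Wasserstein and Hellinger–Kantorovich spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a lower semicontinuous functional on an arbitrary complete metric space generates a gradient flow in the sense of the evolution variational inequality (EVI) if and only if its slope satisfies a pointwise inequality. It follows that the second-order hypotheses in the standard existence theorems are unnecessary. Savaré's local angle condition alone, or the Ohta–Pálfia commutativity condition alone, gives an EVI flow for every lower semicontinuous geodesically semiconvex functional. This existence property is also inherited from tangent cones. We establish it for all RCD$(K,N)$ spaces with $N<\infty$, and for the Wasserstein, Hellinger–Kantorovich and spherical Hellinger–Kantorovich spaces over them and over every Polish geodesic space with the local angle condition. No compactness is assumed.

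## 1. Introduction

Throughout, $(X,d)$ is a complete metric space, $\lambda\in\mathbb R$, and $\phi:X\to(-\infty,\infty]$ is lower semicontinuous (l.s.c.) with $D=\{\phi<\infty\}\ne\emptyset$. We write
$$d_y=d(\cdot,y),\qquad q_y=\tfrac12d_y^2,\qquad B(u,y)=\phi(u)-\phi(y)+\lambda q_y(u)\quad(y\in D).$$
A continuous curve $u:[0,\infty)\to X$ is an *EVI$_\lambda$ solution* if
$$q_y(u_t)-q_y(u_s)+\int_s^tB(u_r,y)\,dr\le0\qquad(0\le s<t,\ y\in D).\tag{1}$$
This is the integrated form of the usual differential inequality [MS20, §3.1]. We say that $\phi$ *generates an EVI$_\lambda$ flow* if a solution starts at every point of $\overline D$.

Any two solutions satisfy $d(u_t,v_t)\le e^{-\lambda t}d(u_0,v_0)$. Once the flow exists, curves of maximal slope are unique and the minimizing movement scheme converges to the flow with explicit error bounds [MS20, §§3–5]. The central problem is therefore existence.

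A *geodesic* is a curve $\alpha:[0,t_0]\to X$ with $d(\alpha_s,\alpha_t)=|\alpha|\,|s-t|$ for a constant $|\alpha|\ge0$. The functional $\phi$ is *$\lambda$-convex* if any $u,y\in D$ are joined by at least one geodesic $\gamma:[0,1]\to X$ with
$$\phi(\gamma_s)\le(1-s)\phi(u)+s\phi(y)-\tfrac\lambda2s(1-s)d^2(u,y).\tag{2}$$
We say that $X$ has the **EVI property** if, for every $\lambda$, every proper l.s.c. $\lambda$-convex functional on $X$ generates an EVI$_\lambda$ flow.

### 1.1 Previous results

The standard existence theorems require second-order control of the squared distance.

- **Convexity of $d^2$.** This underlies the results of Mayer [Ma98] on CAT(0) spaces and of Ambrosio, Gigli and Savaré [AGS08]. Ohta and Pálfia [OP17] assume semiconvexity of $d^2$ together with a first-order *commutativity* condition.
- **Concavity of $d^2$.** This underlies the theory on Alexandrov spaces [PP, Ly06, Oh09]. Savaré [Sa07] assumes semiconcavity of $d^2$ together with the first-order *local angle condition* (LAC).

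Under Ricci curvature bounds, flows are known for particular classes of functionals. Sturm [St18] treats continuous semiconvex functions on locally compact RCD$(K,\infty)$ spaces. On Wasserstein spaces over RCD spaces, the entropy and internal energies are treated in [AGS14, AMS19].

For the Hellinger–Kantorovich distance $\mathsf{HK}$ [LMS18] and its spherical version $\mathsf{SHK}$, Laschos and Mielke [LM19] proved that LAC is inherited from the base space. Semiconcavity fails there in general, and they recovered it under two-sided density bounds. This gave EVI flows for semiconvex internal energies on compact convex subsets of $\mathbb R^d$ [LM22]. Laschos [La26] extended the result to unbounded convex domains under further conditions on the energy.

I could not consult the full texts of two very recent preprints. One [II26] concerns variational convergence of EVI flows. The other [Sp26] goes beyond one-sided curvature bounds by splitting the squared distance. It may overlap with Corollary D below for smooth or Alexandrov base spaces, and I claim no priority for such cases.

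### 1.2 New results

The slope of a functional $\psi$ at a point of its domain is
$$|\partial\psi|(u)=\limsup_{w\to u}\frac{(\psi(u)-\psi(w))^+}{d(u,w)}.$$
It is $0$ at isolated points and $+\infty$ outside the domain. Put $S(u)=|\partial\phi|(u)$.

**Theorem A.** *For any proper l.s.c. functional $\phi$ on any complete metric space, the following are equivalent.*

*(i) $\phi$ generates an EVI$_\lambda$ flow.*

*(ii) Whenever $S(u)<\infty$, there are $\tau_n\downarrow0$ and $z_n\in X$ such that*
$$\frac{d(u,z_n)}{\tau_n}\to S(u),\qquad\frac{\phi(u)-\phi(z_n)}{\tau_n}\to S(u)^2,$$
$$\limsup_n\frac{q_y(z_n)-q_y(u)}{\tau_n}\le-B(u,y)\quad\text{for every }y\in D.$$

*(iii) Whenever $S(u)<\infty$, $y_1,y_2\in D$ and $a_1,a_2\ge0$,*
$$\big|\partial(\phi+a_1q_{y_1}+a_2q_{y_2})\big|^2(u)\ \ge\ S(u)^2+2a_1B(u,y_1)+2a_2B(u,y_2).$$

No convexity, geodesics or compactness are assumed. Condition (iii) with only one point $y_1$ is not sufficient (Section 6).

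To state the geometric consequences, let $\alpha,\beta$ be geodesics with the same initial point, and put
$$\langle\alpha,\beta\rangle_{s,t}=\frac{s^2|\alpha|^2+t^2|\beta|^2-d^2(\alpha_s,\beta_t)}{2st},\qquad N_t(\alpha,\beta)=|\alpha|^2+|\beta|^2+2\langle\alpha,\beta\rangle_{t,t}.$$
The triangle inequality gives $|\langle\alpha,\beta\rangle_{s,t}|\le|\alpha||\beta|$, hence $N_t\ge0$. For nonconstant geodesics the upper angle is defined by $|\alpha||\beta|\cos\angle(\alpha,\beta)=\liminf_{s,t\downarrow0}\langle\alpha,\beta\rangle_{s,t}$. We recall three standard notions.

- *LAC* means that $\sum_{i,j=1}^3b_ib_j\cos\angle(\alpha^i,\alpha^j)\ge0$ for all $b_i\ge0$ and all triples of nonconstant geodesics from a common point.
- *Commutativity* means that for all geodesics $\beta,\gamma:[0,1]\to X$ from a common point, the right derivatives at $0$ of $q_{\gamma_1}(\beta_s)$ and $q_{\beta_1}(\gamma_s)$ exist and are equal.
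- An *ultratangent* at $u$ is an ultralimit of $(X,d/r_n,u)$, with $r_n\downarrow0$, along a nonprincipal ultrafilter on $\mathbb N$.

We also introduce a weakening of LAC.

**Definition.** $X$ satisfies the *adjacent angle condition* (AAC) if for all $a,b,\varepsilon>0$ there are $M,C>0$ such that all geodesics $\alpha,\beta,\gamma$ from a common point satisfy
$$\liminf_{s\downarrow0}Q_s(\alpha,\beta,\gamma)\ge-\varepsilon\big(|\alpha|^2+|\beta|^2+|\gamma|^2\big),\tag{3}$$
where
$$Q_s(\alpha,\beta,\gamma)=\langle\alpha,\gamma\rangle_{as,s}+\langle\beta,\gamma\rangle_{bs,s}+C\,N_{Ms}(\alpha,\beta).$$

Informally, if $\alpha$ and $\beta$ are almost opposite, their angles with $\gamma$ add up to not much more than $\pi$. No rate of convergence in $s$ is required.

**Theorem B.** *A complete metric space has the EVI property under any one of the following hypotheses:*

*(a) it satisfies AAC;*

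*(b) it satisfies commutativity;*

*(c) at every point, some ultratangent has the EVI property, for instance is a Hilbert or CAT(0) space.*

**Theorem C.** *(a) LAC implies AAC.*

*(b) Every RCD$(K,N)$ space with $N<\infty$ and full support satisfies AAC.*

*(c) If a complete separable geodesic space $X$ satisfies AAC, then so do $(\mathcal P_2(X),W_2)$, $(\mathcal M(X),\mathsf{HK})$ and $(\mathcal P(X),\mathsf{SHK})$.*

These three spaces of measures are complete, so we obtain the following.

**Corollary D.** *Let $X$ be an RCD$(K,N)$ space with $N<\infty$ and full support, or a complete separable geodesic space with LAC. Then every proper l.s.c. $\lambda$-convex functional on*
$$X,\qquad(\mathcal P_2(X),W_2),\qquad(\mathcal M(X),\mathsf{HK})\qquad\text{or}\qquad(\mathcal P(X),\mathsf{SHK})$$
*generates an EVI$_\lambda$ flow.*

The LAC case includes all complete Riemannian manifolds, with no curvature bound, and all closed convex subsets of separable Hilbert spaces.

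To my knowledge Theorems A and B, and the RCD cases of Corollary D, are new. Theorems B(a) and C(a) remove semiconcavity from Savaré's theorem, and B(b) removes semiconvexity from the theorem of Ohta and Pálfia. Theorem B(c) proves the sufficiency half of the heuristic in [AGS12] that EVI flows exist when the distance is Hilbertian on small scales. Corollary D gives the existence theory for which [LM19] was preparing, with no restriction on the form of the functional or on densities.

**Method and credit.** We apply Ekeland's principle to $\phi$ perturbed by two squared distances. One is centred at an observer $y$, and the other at a point $z$ of almost steepest descent. The second forces the Ekeland point to lie close to $z$, which shows that the step to $z$ satisfies EVI approximately, uniformly in $y$.

This use of a variational principle is in the spirit of the Clarke–Ledyaev mean value inequalities. Chaining such steps follows the Nagumo–Martin approach to differential equations on closed sets. The gluing argument for Theorem C(c) is Savaré's argument for LAC, as adapted in [LM19, §4.1]. Splitting of tangent cones was used by Núñez-Zimbrón, Pasqualetto and Soultanis to prove a different Hilbertian property, namely universal infinitesimal Hilbertianity.

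## 2. Preliminaries

**Ekeland's principle** [Ek74]. Let $\Psi$ be l.s.c. and bounded below on a complete metric space, let $\Psi(w)<\infty$, and let $\delta>0$. Then there is $u$ with $\Psi(u)\le\Psi(w)$ and $\Psi(v)\ge\Psi(u)-\delta d(u,v)$ for all $v$.

We repeatedly use that
$$|\partial(\psi+f)|(u)\le|\partial\psi|(u)+\operatorname{lip}f(u),\qquad\operatorname{lip}f(u)=\limsup_{w\to u}\frac{|f(w)-f(u)|}{d(u,w)},$$
and that $\operatorname{lip}q_y(u)\le d(u,y)$.

The flow will be constructed from the following two conditions.

**(G)** $B(u,y)\le S(u)\,d(u,y)$ whenever $S(u)<\infty$ and $y\in D$.

**(P)** For all $L\ge1$ and $\varepsilon>0$ there is $\kappa_0>0$ such that the following holds for $0<\kappa<\kappa_0$. Let $u,x,y_1,y_2\in D$ with $u\ne x$, let $a_1,a_2\ge0$, and let $c\in[1/L,L]$. Put $G=a_1q_{y_1}+a_2q_{y_2}$. If
$$\sum_ia_id(u,y_i)\le\kappa\qquad\text{and}\qquad|\partial(\phi+G+c\,d_x)|(u)\le\kappa^2,\tag{4}$$
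then
$$S(u)^2+2\sum_ia_iB(u,y_i)\le c^2+\varepsilon\kappa.\tag{5}$$

Condition (G) and the definition of slope give
$$S(u)=\sup_{y\in D\setminus\{u\}}\frac{B(u,y)^+}{d(u,y)}\qquad(u\in D),\tag{6}$$
with $\sup\emptyset=0$. Thus $\{S\le L\}=\{u:B(u,y)\le L\,d(u,y)\text{ for all }y\in D\}$ is closed. So *under (G) the slope is l.s.c.*

If $\phi$ is $\lambda$-convex, call a geodesic satisfying (2) *admissible*. Along it,
$$\phi(\gamma_s)\le\phi(u)-sB(u,y)+O(s^2).\tag{7}$$
Hence $\lambda$-convexity implies (G).

## 3. Proof of Theorem A

The main work is the following statement, proved in §§3.1–3.3.

**Proposition 1.** *If (G) and (P) hold, then $\phi$ generates an EVI$_\lambda$ flow.*

Assume (G) and (P), and put $\ell=|\lambda|+2$. If $0<S(x)<\infty$, a *steepest sequence at $x$* is a sequence $z_n\to x$, $z_n\ne x$, with $(\phi(x)-\phi(z_n))/d(x,z_n)\to S(x)$.

### 3.1 Descent with control of the slope

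**Lemma 2.** *If $0<S(x)<\infty$, there is a steepest sequence at $x$ with $S(z_n)\le S(x)+\ell\,d(x,z_n)$.*

*Proof.* Write $S=S(x)$, let $0<\eta<S$, and set
$$k(\rho)=S\rho+\tfrac12(|\lambda|+1)\rho^2-\eta\min(\rho,\eta),\qquad\Psi=\phi+k(d_x).$$
By (G),
$$\Psi\ge\phi(x)+\tfrac12d_x^2-\eta\min(d_x,\eta).$$
Since $k'(0)=S-\eta$, the definition of slope gives a point $w$ with $m:=\phi(x)-\Psi(w)>0$. Ekeland's principle gives $z$ with $\Psi(z)\le\phi(x)-m$ and $|\partial\Psi|(z)\le m/\eta$.

Put $\rho=d(x,z)$. The lower bound for $\Psi$ yields $m/\eta\le\rho\le2\eta$. Therefore
$$S(z)\le m/\eta+S+(|\lambda|+1)\rho\le S+\ell\rho,\qquad\phi(x)-\phi(z)\ge k(\rho)\ge(S-\eta)\rho.$$
Let $\eta\downarrow0$. ∎

### 3.2 The key estimate

**Lemma 3.** *Let $0<S(x)<\infty$, let $(z_n)$ be any steepest sequence at $x$, and put $\tau_n=d(x,z_n)/S(x)$. For every $R>0$,*
$$\limsup_{n\to\infty}\ \sup_{y\in D,\ d(x,y)\le R}\left[\frac{q_y(z_n)-q_y(x)}{\tau_n}+B(x,y)\right]\le0.$$

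*Proof.* Write $S=S(x)$ and $R'=R+1$. Fix $\theta\in(0,\frac12]$. Take $\kappa_0$ from (P), with $\varepsilon=S\theta^2$ and with $L$ such that $[S/2,2S]\subset[1/L,L]$. Fix
$$0<\kappa<\min(\kappa_0,1,S\theta^2/2).$$
In particular $\kappa<S/8$.

Abbreviate $z=z_n$, $\tau=\tau_n$ and $r=d(x,z)\le1$. Let $U$ be the closed ball of radius $r$ about $x$. All $o(\cdot)$ terms refer to $n\to\infty$ and are uniform in $y$ and in $u\in U$.

The function $q_y$ is $R'$-Lipschitz on $U$, so the bracket is negative if $B(x,y)<-SR'$. By (G) we may therefore assume $|B(x,y)|\le SR'$.

*Step 1: the perturbation.* Put
$$a_1=\frac{\kappa\theta}{R'},\qquad a_2=\frac\kappa{4r},\qquad G=a_1q_y+a_2q_z.$$
Then $a_1d_y+a_2d_z\le\kappa$ on $U$. For $0\le\rho\le r$ define
$$b(\rho)=\frac{a_1B(x,y)}S+a_2(r-\rho),\qquad c(\rho)=S+b(\rho)-\theta^2\kappa.$$
We have $|b|\le3\kappa/4$ and $|c-S|\le\kappa$.

Let $u\in U$ and $\rho=d(x,u)$. By (G), $\phi(u)\ge\phi(x)-S\rho-o(r)$. Also $\phi(z)=\phi(x)-Sr+o(r)$. Hence
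$$B(u,y)\ge B(x,y)-o(1),\qquad B(u,z)\ge S(r-\rho)-o(r).$$
Together with lower semicontinuity of the slope at $x$, this gives
$$S(u)^2+2a_1B(u,y)+2a_2B(u,z)\ge S^2+2Sb(\rho)-o(1).\tag{8}$$

Define
$$h(\rho)=\int_0^\rho\min(1,t/r^2)\,c(t)\,dt,\qquad\Psi=\phi+G+h(d_x)\quad\text{on }U.$$
Apply Ekeland's principle on $U$ with $w=x$ and $\delta=\kappa^2$. Let $u$ be the resulting point and $\rho=d(x,u)$.

*Step 2: $\rho=r$ for large $n$.* Suppose $\rho<r$, and put $\tilde c=h'(\rho)\in[0,c(\rho)]$. Since $h$ is $C^1$,
$$|\partial(\phi+G+\tilde c\,d_x)|(u)\le\kappa^2.$$
Thus $S-o(1)\le S(u)\le\tilde c+2\kappa$, so $\tilde c\in[S/2,2S]$ for large $n$. As $h'(0)=0$, this also shows $u\ne x$. By (P), the left side of (8) is at most
$$c(\rho)^2+S\theta^2\kappa\le S^2+2Sb(\rho)-S\theta^2\kappa+\kappa^2\le S^2+2Sb(\rho)-\tfrac12S\theta^2\kappa.$$
This contradicts (8) for large $n$, uniformly in $y$.

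*Step 3: comparison with $z$.* We have
$$h(r)=Sr+a_1\tau B(x,y)+\tfrac12a_2r^2-\theta^2\kappa r+o(r).$$
Insert this, $q_z(x)=r^2/2$ and $\phi(u)\ge\phi(x)-Sr-o(r)$ into $\Psi(u)\le\Psi(x)$. The result is
$$a_1\big[q_y(u)-q_y(x)+\tau B(x,y)\big]+a_2q_z(u)\le\theta^2\kappa r+o(r).$$
By Young's inequality,
$$a_1\big[q_y(z)-q_y(u)\big]\le\kappa\theta\,d(u,z)\le a_2q_z(u)+2\theta^2\kappa r.$$
Add these two inequalities and divide by $a_1\tau=\kappa\theta r/(R'S)$. The bracket in the statement is then at most $3\theta R'S+o(1)$. Since $\theta$ is arbitrary, the lemma follows. ∎

### 3.3 Construction of the flow

Fix $x_0$ with $S(x_0)<\infty$. Put $L=e^\ell S(x_0)+1$, choose $R\ge L$, and define
$$Y=\{y\in D:d(x_0,y)\le R\},\qquad K_t=\{u:d(x_0,u)\le Lt,\ S(u)\le e^{\ell t}S(x_0)\}.$$
For $t\le1$ the set $K_t$ is closed and contained in $Y$. By (G), with $\Lambda=L+3|\lambda|R$,
$$|B(u,y)-B(w,y)|\le\Lambda\,d(u,w)\qquad(u,w\in K_1,\ y\in Y).\tag{9}$$

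For $x\in K_t$ and $0\le h\le1-t$, call $x\to z$ an *$(h,\varepsilon)$-step* if $d(x,z)\le Lh$, $S(z)\le e^{\ell h}S(x)$, and
$$q_y(z)-q_y(x)\le-hB(x,y)+\tfrac12\Lambda Lh^2+\varepsilon h\qquad\text{for all }y\in Y.\tag{10}$$
Then $z\in K_{t+h}$. By (9), an $(h,\varepsilon)$-step followed by an $(h',\varepsilon)$-step is an $(h+h',\varepsilon)$-step.

*Short steps exist.* Let $\varepsilon>0$ and $t<1$. From every $x\in K_t$ there are $(\tau,\varepsilon)$-steps with arbitrarily small $\tau>0$. If $S(x)>0$, this follows from Lemmas 2 and 3. If $S(x)=0$, then $B(x,\cdot)\le0$ by (G), and we take $z=x$.

*Steps of every duration $h\le1-t$ exist.* The set
$$Z=\{(\sigma,z)\in[0,h]\times X:\ x\to z\text{ is a }(\sigma,\varepsilon)\text{-step}\}$$
is closed and contains $(0,x)$. Apply Ekeland's principle to $-\sigma$ on $Z$, with the sum metric and $\delta=1/(2+2L)$, and let $(\sigma,z)$ be the resulting point. If $\sigma<h$, a short step from $z$ gives a point $(\sigma+\tau,z')\in Z$ with $d(z,z')\le L\tau$. Then $\tau\le\delta(1+L)\tau=\tau/2$, which is impossible. So $\sigma=h$.

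*Convergence.* Let $h_n=2^{-n}$. Define $u^n_t$ for $t\in h_n\mathbb Z\cap[0,1]$ by successive $(h_n,h_n)$-steps from $x_0$.

Let $m\ge n$ and $h=h_n$. Between consecutive times of the $h$-grid, $u^n$ and $u^m$ make $(h,h)$-steps, say $p\to p'$ and $w\to w'$. Use (10) for the first step with $y=w'$, and for the second with $y=p$:
$$\tfrac12d^2(p',w')\le\tfrac12d^2(p,w)-h\big[B(p,w')+B(w,p)\big]+O(h^2).$$
Here and below the constants depend only on $L,R,\lambda$. Since $B(p,w')+B(w',p)=\lambda d^2(p,w')$, (9) shows that the bracket equals $\lambda d^2(p,w)+O(h)$. Hence
$$d^2(p',w')\le(1+2|\lambda|h)\,d^2(p,w)+O(h^2).$$
The discrete Gronwall lemma gives $d^2(u^n_t,u^m_t)=O(h_n)$ on the $h_n$-grid.

Thus $u^n$ converges at dyadic times, and the limit extends to an $L$-Lipschitz curve $u:[0,1]\to K_1$. By (9), inequality (10) passes to the limit. It holds for every pair $u_s\to u_t$ with $h=t-s$ and $\varepsilon=0$. Summing over partitions of vanishing mesh gives (1) on $[0,1]$ for all $y\in Y$.

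The comparison above used only observers in $K_1$, so it also applies to chains built with two different values of $R$. Hence $u$ does not depend on $R$, and (1) holds for all $y\in D$. Since $S(u_1)<\infty$, we can restart at time $1$ and obtain a solution on $[0,\infty)$.

*General initial points.* Points of finite slope are dense in $D$. Indeed, given $x\in D$, choose a closed ball about $x$ on which $\phi$ is bounded below. Ekeland's principle for $\phi+n\,d_x$ on this ball, with $w=x$ and $\delta=1$, gives $x_n\to x$ with $S(x_n)\le n+1$ for large $n$.

So any $x\in\overline D$ is a limit of points of finite slope. By the contraction estimate, the corresponding solutions converge locally uniformly. By (G), $\phi$ is bounded below on bounded sets, so Fatou's lemma gives (1) for the limit. This proves Proposition 1. ∎

### 3.4 The equivalences

**(i)⇒(ii).** Let $(u_t)$ be the solution from $u$. Put $S=S(u)<\infty$ and $\rho(t)=d(u,u_t)$. By (1) and lower semicontinuity,
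$$\limsup_{t\downarrow0}\frac{q_y(u_t)-q_y(u)}t\le-B(u,y).$$
Since $q_y(u_t)-q_y(u)\ge-d(u,y)\rho(t)$, we get $\liminf\rho(t)/t\ge B(u,y)/d(u,y)$ for $y\ne u$. Letting $y\to u$ gives $\liminf\rho(t)/t\ge S$.

Taking $y=u$ in (1) gives
$$\tfrac12\rho(t)^2\le\int_0^t\Big(\phi(u)-\phi(u_r)-\tfrac\lambda2\rho(r)^2\Big)dr.\tag{11}$$
For any $S'>S$, the integrand is at most $S'\rho(r)$ for small $r$. The inequality $\rho(t)^2\le2S'\int_0^t\rho$ implies $\rho(t)\le S't$. So $\rho(t)/t\to S$.

Now (11) gives $\limsup_{t\downarrow0}(\phi(u)-\phi(u_t))/t\ge S^2$, and the definition of slope gives the reverse inequality. Take $z_n=u_{\tau_n}$ along a sequence realizing this upper limit.

**(ii)⇒(iii).** Put $\psi=\phi+\sum a_iq_{y_i}$, $\sigma=|\partial\psi|(u)$ and $S=S(u)$. Then
$$\sigma S\ge\limsup_n\frac{\psi(u)-\psi(z_n)}{\tau_n}\ge S^2+\sum a_iB(u,y_i).$$
Conclude with $\sigma^2\ge2\sigma S-S^2$.

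**(iii)⇒(i).** With a single observer, (iii) gives $(S(u)+a\,d(u,y))^2\ge S(u)^2+2aB(u,y)$. Letting $a\downarrow0$ proves (G).

Under (4), the slope $S(u)$ is finite and $|\partial(\phi+G)|(u)\le c+\kappa^2$. So (iii) bounds the left side of (5) by $(c+\kappa^2)^2$. This proves (P), and Proposition 1 applies. ∎

## 4. Proof of Theorem B

Let $\phi$ be $\lambda$-convex, so that (G), (6) and (7) hold.

### 4.1 The adjacent angle condition

We verify (P). Suppose $\alpha,\gamma$ are unit-speed geodesics from $u$, and $\gamma$ ends at $y$. The triangle inequality gives
$$d_y(\alpha_s)-d_y(u)\le d(\alpha_s,\gamma_t)-t\le\frac{d^2(\alpha_s,\gamma_t)-t^2}{2t},$$
that is,
$$\frac{d_y(\alpha_s)-d_y(u)}s\le-\langle\alpha,\gamma\rangle_{s,t}+\frac s{2t}.\tag{12}$$

Given $L$ and $\varepsilon$, put $\theta=\min(1,\varepsilon/(24L))$. Take $M,C$ from AAC with $a=\theta$, $b=1/\theta$ and tolerance $\theta$. Let $\kappa$ be so small that
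$$4L\kappa\le\theta,\qquad16CL\kappa\le\theta,\qquad(4L+4)\kappa\le\varepsilon/2.$$

Assume (4). Write $S=S(u)$, $d_i=d(u,y_i)$ and $B_i=B(u,y_i)$. Then $S\le c+2\kappa$. If $S\le c-\kappa$, then (G) bounds the left side of (5) by $S^2+2\kappa S\le c^2$. So assume $S>c-\kappa>0$.

Choose the following unit-speed geodesics from $u$:

- $\alpha$ with $\phi(\alpha_s)\le\phi(u)-(S-\kappa^2)s+o(s)$, using (6) and (7);
- $\beta$ ending at $x$;
- for each $i$ with $d_i>0$, an admissible $\gamma^i$ ending at $y_i$, so that $\phi(\gamma^i_s)\le\phi(u)-sB_i/d_i+o(s)$.

By (4), every unit-speed geodesic $\omega$ from $u$ satisfies
$$\big[\phi(\omega_s)-\phi(u)\big]+\big[G(\omega_s)-G(u)\big]+c\big[d_x(\omega_s)-d_x(u)\big]\ge-\kappa^2s-o(s),\tag{13}$$
and the middle bracket is at most $\kappa s+o(s)$.

*Step 1: $\alpha$ and $\beta$ are almost opposite.* With $\omega=\alpha$, (13) gives
$$d_x(\alpha_s)-d_x(u)\ge(1-4L\kappa)s-o(s).$$
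Hence $d(\alpha_s,\beta_s)\ge(2-4L\kappa)s-o(s)$, and so $\limsup_{s\downarrow0}N_s(\alpha,\beta)\le16L\kappa$. By (3),
$$\langle\alpha,\gamma^i\rangle_{\theta s,s}+\langle\beta,\gamma^i\rangle_{s/\theta,s}\ge-4\theta-o(1).\tag{14}$$

*Step 2: the variation of $G$ along $\alpha$.* With $\omega=\gamma^i$, (13) and (12) give
$$\frac{B_i}{cd_i}-2L\kappa-o(1)\le\frac{d_x(\gamma^i_s)-d_x(u)}s\le-\langle\beta,\gamma^i\rangle_{s/\theta,s}+\frac\theta2.$$
By (14), $\langle\alpha,\gamma^i\rangle_{\theta s,s}\ge B_i/(cd_i)-5\theta-o(1)$. Applying (12) again,
$$\limsup_{s\downarrow0}\frac{d_{y_i}(\alpha_s)-d_i}s\le-\frac{B_i}{cd_i}+6\theta.$$
Multiply by $a_id_i$ and sum. Terms with $d_i=0$ contribute nothing, so
$$\limsup_{s\downarrow0}\frac{G(\alpha_s)-G(u)}s\le-\frac1c\sum a_iB_i+6\theta\kappa.$$

*Step 3: conclusion.* Insert this bound into (13) with $\omega=\alpha$:
$$S+\frac1c\sum a_iB_i\le c+6\theta\kappa+2\kappa^2.$$
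Since $|S-c|\le2\kappa$, we have $S^2\le2cS-c^2+4\kappa^2$. Therefore
$$S^2+2\sum a_iB_i\le c^2+12L\theta\kappa+(4L+4)\kappa^2\le c^2+\varepsilon\kappa.$$
So (P) holds, and Proposition 1 applies. ∎

### 4.2 Commutativity

We verify condition (ii) of Theorem A at a point $x$ with $S=S(x)<\infty$. If $S=0$, take $z_n=x$ and use (G).

Let $S>0$. Fix $y\in D$ and $m>-B(x,y)/S$. For $0<\kappa\le1$ put
$$\Psi_\kappa=\phi-\kappa q_y+(S+\kappa m)\,d_x+\ell q_x.$$
We claim that $x$ minimizes $\Psi_\kappa$ for all small $\kappa$.

By (G),
$$\Psi_\kappa-\Psi_\kappa(x)\ge\kappa\big(m-d(x,y)\big)d_x+q_x.$$
Suppose the claim fails along a sequence $\kappa\downarrow0$. Ekeland's principle gives points $u=u_\kappa$ with $\Psi_\kappa(u)<\Psi_\kappa(x)$ and $|\partial\Psi_\kappa|(u)\le\kappa^2$. Then $0<\rho:=d(x,u)=O(\kappa)$, and $c:=S+\kappa m+\ell\rho\to S$.

Let $\beta,\gamma:[0,1]\to X$ be admissible geodesics from $u$ to $x$ and to $y$. Let $p$ be the common derivative at $0$ of $q_y(\beta_s)$ and $q_x(\gamma_s)$. Testing the slope bound along $\beta$ and $\gamma$ and using (7), we get
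$$-B(u,x)-\kappa p-c\rho\ge-\kappa^2\rho,$$
$$-B(u,y)+\kappa\,d^2(u,y)+cp/\rho\ge-\kappa^2d(u,y).$$
By (G), $-B(u,x)=B(x,u)-\lambda\rho^2\le S\rho+|\lambda|\rho^2$. The first inequality therefore gives $p/\rho\le\kappa-m$. The second then gives $B(u,y)\le-Sm+O(\kappa)$. By lower semicontinuity $B(x,y)\le-Sm$, contrary to the choice of $m$. This proves the claim.

For any steepest sequence $(z_n)$ at $x$, the inequality $\Psi_\kappa(z_n)\ge\Psi_\kappa(x)$ now yields
$$\limsup_n\frac{q_y(z_n)-q_y(x)}{d(x,z_n)}\le m.$$
Letting $m\downarrow-B(x,y)/S$ gives (ii), with $\tau_n=d(x,z_n)/S$. ∎

### 4.3 Ultratangents

We verify condition (iii) of Theorem A at a point $u$ with $S=S(u)<\infty$. Let $(T,d_T,o)=\lim_\omega(X,d/r_n,u)$ have the EVI property, and put $f_n=(\phi-\phi(u))/r_n$. Define
$$E=\Big\{\big([w_n],\lim_\omega t_n\big)\in T\times\mathbb R:\ (t_n)\text{ bounded},\ t_n\ge f_n(w_n)\Big\}.$$
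This is the ultralimit of the epigraphs of the $f_n$. Ultralimits are complete, so $E$ is closed. By (G), $t\ge-S\,d_T(o,w)$ for $(w,t)\in E$.

Thus $E$ is the epigraph of an l.s.c. function $f$ on $T$ with $f(o)=0$ and $|\partial f|(o)\le S$. Ultralimits of admissible geodesics show that $f$ is $0$-convex, because the $\lambda$-term in (2) becomes $O(r_n)$ after rescaling.

For $y\in D\setminus\{u\}$, let $\gamma$ be a unit-speed admissible geodesic from $u$ to $y$. It defines a unit-speed ray $\gamma^y(a)=[\gamma_{ar_n}]$ in $T$. By (7),
$$f(\gamma^y(a))\le-a\,B(u,y)/d(u,y).\tag{15}$$
With (6), this gives $|\partial f|(o)=S$.

Let $\psi=\phi+\sum a_iq_{y_i}$ and $\sigma=|\partial\psi|(u)$. Terms with $y_i=u$ affect neither side of (iii), so we discard them. Put $d_i=d(u,y_i)$, $p_i=\gamma^{y_i}(1)$ and $H=\sum a_id_iq_{p_i}$. For $w=[w_n]$, the triangle inequality gives
$$\lim_\omega\frac{q_{y_i}(w_n)-q_{y_i}(u)}{r_n}\le d_i\big(d_T(w,p_i)-1\big)\le d_i\big(q_{p_i}(w)-q_{p_i}(o)\big).$$
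If $f(w)<\infty$, choose a sequence representing $(w,f(w))\in E$. Then
$$f(w)+H(w)-H(o)\ge\lim_\omega\frac{\psi(w_n)-\psi(u)}{r_n}\ge-\sigma\,d_T(o,w).$$
So $|\partial(f+H)|(o)\le\sigma$.

By hypothesis $f$ generates an EVI$_0$ flow. Theorem A for $f$, together with (15), gives
$$\sigma^2\ge S^2-2\sum a_id_if(p_i)\ge S^2+2\sum a_iB(u,y_i).$$
This is (iii). ∎

## 5. Proof of Theorem C

### 5.1 LAC implies AAC

Write $[\alpha,\beta]=\liminf_{s,t\downarrow0}\langle\alpha,\beta\rangle_{s,t}$. Apply LAC with weights $|\alpha|$, $|\beta|$ and $2\varepsilon|\gamma|$, omitting constant geodesics:
$$|\alpha|^2+|\beta|^2+2[\alpha,\beta]+4\varepsilon\big([\alpha,\gamma]+[\beta,\gamma]\big)+4\varepsilon^2|\gamma|^2\ge0.$$
Dividing by $4\varepsilon$ gives (3) with $M=1$ and $C=1/(4\varepsilon)$. ∎

### 5.2 RCD spaces

We use two known facts.

1. If $X$ is RCD$(K,N)$ with $N<\infty$, $o_n\in X$ and $s_n\to0$, then a subsequence of $(X,d/s_n,o_n)$, with normalized measures, converges in the pointed measured Gromov–Hausdorff sense to an RCD$(0,N)$ space. This is Gromov compactness together with stability [GMS15].
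2. An RCD$(0,N)$ space containing a line is isometric to a product $\mathbb R\times Z$ in which the line is $\mathbb R\times\{z_0\}$. This is Gigli's splitting theorem [Gi13].

Suppose AAC fails for some $a,b,\varepsilon$. Take $M=n$ and $C=n^4$. We obtain geodesics $\alpha^n,\beta^n,\gamma^n$ from a point $o_n$, normalized so that their squared speeds sum to $1$, and arbitrarily small $s_n$ with $Q_{s_n}<-\varepsilon$. Choose $s_n\to0$ so that the three geodesics are defined on $[0,ns_n]$.

The first two terms of $Q_{s_n}$ sum to at least $-1$. Hence $N_{ns_n}(\alpha^n,\beta^n)\le n^{-4}$, and
$$\langle\alpha^n,\gamma^n\rangle_{as_n,s_n}+\langle\beta^n,\gamma^n\rangle_{bs_n,s_n}<-\varepsilon.\tag{16}$$
The excess $e_n(t)=t(|\alpha^n|+|\beta^n|)-d(\alpha^n_t,\beta^n_t)$ is nonnegative and nondecreasing. Moreover
$$N_t(\alpha^n,\beta^n)\ge(|\alpha^n|-|\beta^n|)^2+(e_n(t)/t)^2.$$
So $|\alpha^n|-|\beta^n|\to0$, and $e_n(ts_n)/s_n\le1/n$ for $t\le n$.

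Rescale distance and time by $1/s_n$ and pass to a subsequential limit. We obtain rays $\alpha,\beta,\gamma$ in an RCD$(0,N)$ space with $|\alpha|=|\beta|=v$ and $d(\alpha_t,\beta_t)=2vt$. By (16),
$$\langle\alpha,\gamma\rangle_{a,1}+\langle\beta,\gamma\rangle_{b,1}\le-\varepsilon.$$

If $v=0$, both terms vanish. If $v>0$, then $\alpha$ and $\beta$ form a line. In the splitting, $\alpha_t=(vt,z_0)$, $\beta_t=(-vt,z_0)$ and $\gamma_1=(p,z)$ for some $p,z$. The two terms are then $vp$ and $-vp$. In both cases we have a contradiction. ∎

### 5.3 Spaces of measures

Fix $a,b,\varepsilon$ and the corresponding constants $M,C$ for $X$. Since $N_t\ge0$, we may assume $C\ge1/(4\varepsilon)$. By homogeneity it suffices to consider geodesics defined on $[0,1]$.

**Lemma 4.** *Let $\mu^1,\mu^2,\mu^3$ be geodesics from a common point in a metric space $(Y,d_Y)$. Let $\Pi$ be a finite Borel measure on triples $(\omega^1,\omega^2,\omega^3)$ of geodesics in another metric space, each triple having a common initial point. Suppose that*
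$$|\mu^i|^2=\int|\omega^i|^2\,d\Pi,\qquad d_Y^2(\mu^i_s,\mu^j_t)\le\int d^2(\omega^i_s,\omega^j_t)\,d\Pi.$$
*If $\Pi$-almost every triple satisfies (3), then so does $(\mu^1,\mu^2,\mu^3)$, with the same constants.*

*Proof.* The hypotheses give $\langle\mu^i,\mu^j\rangle_{s,t}\ge\int\langle\omega^i,\omega^j\rangle_{s,t}\,d\Pi$. Therefore $Q_s(\mu^1,\mu^2,\mu^3)\ge\int Q_s\,d\Pi$. The integrand is bounded below by the integrable function $-\sum|\omega^i|^2$, so Fatou's lemma applies. ∎

**The Wasserstein space.** Each geodesic $\mu^i$ in $\mathcal P_2(X)$ is the family of time marginals of a probability measure $\pi^i$ on geodesics of $X$, with $|\mu^i|^2=\int|\omega|^2d\pi^i$ [Li07, Thm. 6]. Glue $\pi^1,\pi^2,\pi^3$ along their common initial marginal and apply Lemma 4.

**Cones.** The cone $\mathfrak C(Y)$ over a metric space $Y$ carries the distance
$$d_{\mathfrak C}^2([x,r],[x',r'])=(r-r')^2+4rr'\sin^2\big(\tfrac12\min(d_Y(x,x'),\pi)\big).$$
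For small $t$, the geodesics from $[x,1]$ are exactly the curves
$$\omega_t=[\xi_{\sigma(t)},r(t)],\qquad r(t)e^{\mathrm i\sigma(t)}=1+t(p+\mathrm iv),$$
where $p\in\mathbb R$, $v\ge0$, and $\xi$ is a unit-speed geodesic from $x$, or is constant if $v=0$. See [BH99, I.5.10] and [LM19, §2.3].

Put $\bar\omega_t=\xi_{vt}$, so that $|\omega|^2=p^2+|\bar\omega|^2$. We have $r(t)=1+pt+O(t^2)$ and $\sigma(t)=vt+O(t^2)$. Hence, for two such geodesics and fixed $k,k'>0$,
$$d_{\mathfrak C}^2(\omega_{ks},\omega'_{k's})=s^2(kp-k'p')^2+d_Y^2(\bar\omega_{ks},\bar\omega'_{k's})+O(s^3).$$
It follows that
$$Q_s(\omega^1,\omega^2,\omega^3)=Q_s(\bar\omega^1,\bar\omega^2,\bar\omega^3)+(p_1+p_2)p_3+C(p_1+p_2)^2+O(s).\tag{17}$$
The terms involving the $p_i$ sum to at least $-p_3^2/(4C)\ge-\varepsilon p_3^2$. So (3) in $Y$ implies (3) at all points $[x,1]$ of the cone. Conversely, taking all $p_i=0$ shows that (3) at these points implies (3) in $Y$.

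**The Hellinger–Kantorovich space.** For a measure $\nu$ on $\mathfrak C(X)$, let $\mathfrak h\nu$ be the image of $r^2\nu$ under $[x,r]\mapsto x$. We use two facts from [LMS18, §7 and Thms. 8.4, 8.6].

- $\mathsf{HK}^2(\mu,\mu')$ is the infimum of $\int d_{\mathfrak C}^2$ over finite measures on $\mathfrak C(X)^2$ whose marginals $\nu,\nu'$ satisfy $\mathfrak h\nu=\mu$ and $\mathfrak h\nu'=\mu'$.
- Every $\mathsf{HK}$ geodesic has the form $\mu_t=\mathfrak h(e_t)_\#\pi$, where $e_t$ is evaluation at time $t$ and $\pi$ is a finite measure on cone geodesics with $|\mu|^2=\int|\omega|^2d\pi$.

Let $\mu^1,\mu^2,\mu^3$ be geodesics from $\mu_0$, with such measures $\pi^i$. Split $\pi^i=\pi^i_++\pi^i_o$ according to whether the initial radius $r_0$ is positive or zero.

In $\pi^i_+$, divide the radial coordinate of each curve by $r_0$ and weight the measure by $r_0^2$. This changes neither $\mathfrak h(e_t)_\#\pi^i_+$ nor $\int|\omega|^2d\pi^i_+$. The three resulting measures have the same initial marginal $\mu_0\otimes\delta_1$, so they can be glued to a measure $\Pi_+$ on triples.

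Let $\Pi_i$ be the image of $\pi^i_o$ under the map that puts a curve in position $i$ and the constant curve at the apex in the other two positions. Then $\Pi=\Pi_++\Pi_1+\Pi_2+\Pi_3$ satisfies the two displayed hypotheses of Lemma 4.

Condition (3) holds $\Pi_+$-almost everywhere by (17). It holds $\Pi_i$-almost everywhere because two of the three curves are constant, which makes $Q_s\ge0$. Lemma 4 now gives AAC for $\mathsf{HK}$.

**The spherical space.** By [LM19, Thm. 3.4], $(\mathcal M(X),\mathsf{HK})$ is the cone over $(\mathcal P(X),\mathsf{SHK})$, where $\mathsf{SHK}=\arccos(1-\mathsf{HK}^2/2)$. The converse implication after (17) gives AAC for $\mathsf{SHK}$. This completes the proofs of Theorem C and Corollary D. ∎

## 6. Sharpness and scope

**Two observers are needed in Theorem A.** Let $X=(\mathbb R^2,\|\cdot\|_\infty)$, $\phi(x)=x_1$ and $\lambda=0$, so that $S\equiv1$.

Put $w=u-y$, so that $B(u,y)=w_1$. In the unit direction $-(1,\operatorname{sgn}w_2)$, the derivative of $q_y$ at $u$ is at most $-w_1$. Hence $\sigma=|\partial(\phi+aq_y)|(u)$ satisfies $\sigma\ge1+aw_1$, and so $\sigma^2\ge2\sigma-1\ge1+2aB(u,y)$. Thus (iii) holds with one observer.

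Now take $u=0$, $y_1=(-1,2)$, $y_2=(-1,-2)$ and $a_1=a_2=1$. Near $0$ we have $q_{y_1}+q_{y_2}=4+x_2^2$. The left side of (iii) is $1$ and the right side is $5$, so there is no EVI$_0$ flow. The example also shows that Theorem B needs some hypothesis on the space.

**Scope.** Theorem A applies to every complete metric space, whereas the conditions in Theorem B are only claimed to be sufficient. The proof of Theorem C(b) uses $N<\infty$. I do not know whether every RCD$(K,\infty)$ space has the EVI property.
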